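# Uniformization and finite generation under nonnegative orthogonal bisectional curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lee and Tam asked whether a complete Kähler manifold with nonnegative orthogonal bisectional curvature, nonnegative Ricci curvature and maximal volume growth is biholomorphic to ℂⁿ. We prove that it is, and that its holomorphic functions of polynomial growth form a polynomial ring. The proof combines the subexponential conjugacies of Abate, Abbondandolo and Majer with a new asymptotic three-circle theorem that allows negative holomorphic sectional curvature.

## 1. Introduction

Let $(M,g)$ be a complete, connected, noncompact Kähler manifold of complex dimension $n\ge2$. Fix $p\in M$, and put $r=d(p,\cdot)$ and $B(R)=\{r<R\}$. Maximal volume growth means $\operatorname{vol}B(R)\ge cR^{2n}$ for all $R$.

We write $\mathrm{BK}\ge0$ if $R(X,\bar X,Y,\bar Y)\ge0$ for all $(1,0)$-vectors $X,Y$, and $\mathrm{OB}\ge0$ if this holds whenever $X\perp Y$. For holomorphic $f$, set
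$$\deg f=\limsup_{R\to\infty}\frac{\log\sup_{B(R)}|f|}{\log R},\qquad \mathcal O_d=\{f:\deg f\le d\}.$$

### Previous results

Yau conjectured that $\mathrm{BK}>0$ forces $M\cong\mathbb C^n$. Under $\mathrm{BK}\ge0$ and maximal volume growth, the biholomorphism was obtained by Chau–Tam [CT] for bounded curvature and by Liu [L3] in general; see also [LT1]. Under $\mathrm{BK}\ge0$, Liu proved that the ring $\bigcup_d\mathcal O_d$ is finitely generated [L2], and the sharp bound on $\dim\mathcal O_d$ is due to Ni and Chen–Fu–Yin–Zhu (see [L1]).

In 2026, Datar–Pingali–Seshadri uniformized Kähler surfaces of positive sectional curvature [DPS1]. They report in [DPS2] that OpenAI has announced a proof of Yau's conjecture for $\mathrm{BK}>0$. I have not seen that manuscript and do not use it.

These statements do not cover $\mathrm{OB}\ge0$. Ni–Zheng [NZ] constructed metrics with $\mathrm{OB}\ge0$, $\mathrm{Ric}\ge0$ and maximal volume growth whose holomorphic sectional curvature is somewhere negative (see also the appendix of [LT2]).

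For this larger class, Lee and Tam [LT2, Corollary 1.1] proved that $M$ is biholomorphic to a pseudoconvex domain in $\mathbb C^n$ and carries a nonconstant holomorphic function of polynomial growth. They asked whether $M\cong\mathbb C^n$. Theirs is the best result I know of for the class. The biholomorphism is known if the volume ratio is almost Euclidean [LS], or under the stronger curvature condition weakly PIC1 [CLP].

### New results

**Theorem 1.** *Suppose that $\mathrm{OB}\ge0$, $\mathrm{Ric}\ge0$, and $M$ has maximal volume growth. Then there are real numbers $1\le w_1\le\dots\le w_n$ and a biholomorphism $z=(z_1,\dots,z_n):M\to\mathbb C^n$ with*
$$\max_i|z_i|^{1/w_i}=r^{1+o(1)}\qquad(r\to\infty).$$
*Moreover:*

*(a) $\mathcal O_d$ is spanned by the monomials $z^\alpha$ with $w\cdot\alpha\le d$. In particular, the ring of holomorphic functions of polynomial growth is $\mathbb C[z_1,\dots,z_n]$.*

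*(b) For each integer $d\ge1$ we have $\dim\mathcal O_d\le\binom{n+d}{n}$, with equality only if $M$ is flat $\mathbb C^n$.*

When $\mathrm{Ric}\ge0$, maximal volume growth is equivalent to the Euclidean Sobolev inequality. The next theorem keeps that inequality and drops the sign of the Ricci curvature.

**Theorem 2.** *Suppose that $M$ has bounded curvature, $\mathrm{OB}>0$, and $\|\phi\|_{2n/(n-1)}\le C\|\nabla\phi\|_2$ for all $\phi\in C_c^\infty(M)$. Then $M$ is biholomorphic to $\mathbb C^n$.*

The case with neither a volume nor a Sobolev hypothesis is not treated here.

### Method

Abate, Abbondandolo and Majer [AAM] identify an increasing union of balls with $\mathbb C^n$ by solving the conjugacy equations for the transition maps in the space of subexponential sequences. Their work builds on Rosay–Rudin and Jonsson–Varolin, whose methods Chau and Tam brought into Kähler geometry.

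The method needs control of the linear parts, as the counterexample in [AAM, §4] shows. Chau and Tam obtain this control from Cao's Harnack inequality, while Liu's approach rests on his three-circle theorem [L1]. Neither tool is available under $\mathrm{OB}\ge0$. Proposition 5 replaces them. Its main point is that a one-sided bound makes the radial holomorphic sectional curvature absolutely integrable over all scales.

The bare biholomorphism in Theorem 1 can also be deduced from the charts of Section 2 and the Bera–Verma solution of Bedford's conjecture [BV]. That theorem asserts no growth bounds, so it does not give the polynomial structure. We use [BV] only for Theorem 2.

Sections 2–6 assume the hypotheses of Theorem 1. A sequence is *subexponential* if its norm is at most $e^{o(k)}$. The unit ball of $\mathbb C^n$ is $\mathbb B$.

## 2. Charts at all scales

We use [LT2, Theorem 1.2(II) and Corollary 2.1]. If $\mathrm{OB}\ge0$, $\mathrm{Ric}\ge0$ and all unit balls have volume at least $v$, then there is a complete Kähler–Ricci flow $\partial_sg=-2\,\mathrm{Ric}$ on $[0,S]$ that preserves both curvature conditions and satisfies
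$$|\mathrm{Rm}|\le a/s,\qquad \operatorname{inj}\ge\sqrt{s/a}.\tag{1}$$
Here $S$ and $a$ depend only on $n$ and $v$.

Apply this to $R^{-2}g$, scale back, and let $R\to\infty$. The local estimates of Chen [Ch] and Shi give a limit flow on $[0,\infty)$ starting from $g$, with the same properties. The standard distance distortion estimate [P, Lemma 8.3] gives
$$d_g-C\sqrt s\le d_{g(s)}\le d_g.$$
By (1), we also have $g(s)\ge s^{-C}g(1)$ for $s\ge1$.

The metrics $g(s)/s$ have uniformly bounded geometry. By [TY, Proposition 1.2], there are holomorphic embeddings $\mathbb B\to M$ sending $0$ to $p$ under which $g(s)/s$ is uniformly equivalent to the Euclidean metric.

Take $s=\rho^{2k}$, with $\rho$ large and fixed, and invert these embeddings. We obtain biholomorphisms $\psi_k:U_k\to\mathbb B$ with $\psi_k(p)=0$ and $U_k\subset U_{k+1}$, such that
$$B(c\rho^k)\subset U_k\subset B(C\rho^k),\qquad |\psi_k|\le C\rho^{-k}r,\tag{2}$$
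$$c\rho^{-Ak}|v|\le|d\psi_k(v)|\le C\rho^{-k}|v|\qquad(v\in T_pM)\tag{3}$$
for some $A$.

Each $\mathcal O_d$ is finite dimensional. Indeed, suppose $f\in\mathcal O_d$ vanishes at $p$ to order $m>d$. The Schwarz lemma and (2) give $|f(x)|\le\rho^{dk+o(k)}|\psi_k(x)|^m\to0$, so $f=0$.

## 3. The Green function

From here through Section 6 we work with the original metric $g$. Let $G(x,y)$ be the minimal positive Green function. The Li–Yau and Cheng–Yau estimates give
$$G(x,y)\asymp d(x,y)^{2-2n},\qquad|\nabla_xG(x,y)|\le C\,d(x,y)^{1-2n}.$$
Write $G=G(\cdot,p)$ and define
$$b=G^{1/(2-2n)},\quad u=\tfrac12b^2,\quad q=|\nabla b|^2,\quad Q=|\nabla^2u-qg|^2+\mathrm{Ric}(\nabla u,\nabla u).$$
Then $u\asymp r^2$, $0\le q\le C_0$, $|\nabla u|^2=2uq$ and $\Delta u=2nq$. Near $p$, interior estimates give $|\nabla^ju|\le C_jr^{2-j}$. Hence the pole contributes no boundary term to the integrations by parts in Section 4.

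**Lemma 3.** $\displaystyle\int_M(Q+r|\nabla q|)\,r^{-2n}<\infty$.

*Proof.* The bound on $Q$ is due to Colding [Co], and we recover it along the way. Bochner's formula for $u$ gives $u\Delta q-(2n-2)\langle\nabla u,\nabla q\rangle=Q$. Equivalently, $\Delta(qG)=GQ/u$ off $p$.

Thus $(C_0-q)G$ extends to a nonnegative superharmonic function on $M$ that tends to zero at infinity. Its Riesz representation reads
$$C_0-q(x)=\int K(x,y)\,d\mu(y),\qquad K(x,y)=\frac{G(x,y)}{G(x,p)},$$
where $\mu$ has density $GQ/u\asymp Qr^{-2n}$ off $p$. Since $\liminf_{x\to\infty}K(x,y)\ge c$, Fatou's lemma gives $\mu(M)<\infty$.

It remains to bound $\int|\nabla_xK|\,r(x)^{1-2n}dx$ uniformly in $y\ne p$. Put $R=r(y)$ and $r=r(x)$. Then
$$|\nabla_xK|\le C\begin{cases}r^{2n-3}R^{2-2n},& r\le R/2,\\ R^{2n-2}\,d(x,y)^{1-2n},&R/2\le r\le4R,\\ R\,r^{-2},&r\ge4R.\end{cases}$$
For the last case, note that $G(x,y)-G(x,p)$ is harmonic in $x$ and is $O(Rr^{1-2n})$, so its gradient is $O(Rr^{-2n})$. By volume comparison, each of the three regions contributes at most a constant. ∎

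Put $\chi=(t-u)_+$, and fix $C_1$ with $\{u\le t\}\subset B_t:=B(C_1\sqrt t)$. For $t\ge1$ define
$$\varepsilon(t)=t^{-n}\int_{B_t}\bigl(Q+\sqrt t\,|\nabla q|\bigr),\qquad \bar q(t)=\frac{\int q\chi^3}{\int\chi^3}.$$
Lemma 3 and Fubini's theorem give $\int_1^\infty\varepsilon\,dt/t<\infty$. Also $\varepsilon(t)\to0$, because $\varepsilon(t)\le C\varepsilon(t')$ for $t\le t'\le2t$.

Since $\int\chi^3\asymp t^{n+3}$, Buser's $L^1$ Poincaré inequality on $B_t$ gives
$$\int_{B_t}|q-\bar q|\le Ct^n\varepsilon,\qquad t\bar q\,'=\frac{3t\int(q-\bar q)\chi^2}{\int\chi^3}=O(\varepsilon).\tag{4}$$

We now use unitary frames and sum over repeated indices. Let $V=u_{\bar i}\partial_i$ and $Z=V+\bar V=\nabla u$. Then
$$Vu=|V|^2=uq,\qquad\operatorname{div}V=nq.$$
Define
$$E_{i\bar j}=u_{i\bar j}-q\delta_{ij},\qquad e=u^{-1}E_{i\bar j}u_{\bar i}u_j,\qquad H=R(V,\bar V,V,\bar V).$$
The tensor $E$ is traceless, and $e^2+|E|^2+\sum|u_{ij}|^2\le CQ$. The Kähler condition gives
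$$\nabla_{\bar i}E_{i\bar j}=(n-1)q_{\bar j}.\tag{5}$$
In Sections 3 and 4, the hypothesis $\mathrm{OB}\ge0$ enters only through
$$H\le|V|^2\,\mathrm{Ric}(V,\bar V)\le CuQ.\tag{6}$$

**Lemma 4.** $H/u=\bar V(Vq)-Ze-qe+O(Q)$.

*Proof.* Let $\alpha=u_{ij}u_{\bar i}u_{\bar j}$ and $\beta=u_{i\bar j}u_{\bar i}u_j=u(q^2+e)$. Since $\alpha+\beta=V(uq)$, we have $\alpha=u(Vq-e)$.

Differentiate the definitions of $\alpha$ and $\beta$:
$$\bar V\alpha=u_{ij\bar k}u_{\bar i}u_{\bar j}u_k+O(uQ),$$
$$V\beta=u_{i\bar kj}u_{\bar i}u_{\bar j}u_k+uq^3+2uqe+q\alpha+O(uQ).$$
By the Ricci identity, the two third-order terms differ by $H$. Hence
$$H=\bar V\alpha-V\beta+uq^3+2uqe+q\alpha+O(uQ).$$
Now substitute $\bar V\alpha=q\alpha+u\bar V(Vq-e)$ and $V\beta=q\beta+u(2qVq+Ve)$. ∎

## 4. An asymptotic three-circle theorem

For $f\not\equiv0$ holomorphic near $\{u\le t\}$, put
$$I=\int|f|^2q\chi^3,\qquad D=\int\bar f\,(Vf)\,\chi^3=\frac14\int|\partial f|^2\chi^4,$$
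$$N_f(t)=D/I,\qquad\|f\|_t^2=t^{-n-3}I.$$
The function $N_f$ is a smoothed version of the frequency of Almgren and Colding–Minicozzi [CM].

Integration by parts gives, for $m\ge2$,
$$\int(V\phi)\chi^m=\int\phi\,q\,\bigl(mt\chi^{m-1}-(n+m)\chi^m\bigr).\tag{7}$$
Taking $\phi=|f|^2$ and $m=3$, we get
$$tI'=(n+3)I+D,\qquad t\,\partial_t\log\|f\|_t^2=N_f\ge0.\tag{8}$$
For $f=1$ this shows $\int q\chi^3=ct^{n+3}$, so $\bar q\asymp1$.

There is a constant $\Lambda>1$ such that, for all $t>0$,
$$c\|f\|_t^2\le\sup_{\{u\le t\}}\bigl(|f|^2+t|\partial f|^2\bigr)\le C\|f\|_{\Lambda t}^2.\tag{9}$$
To see this, let $\omega_\tau$ be the harmonic measure of $\{u<\tau\}$ at $p$. The coarea formula gives
$$I=c\int_0^t(t-\tau)^3\tau^{n-1}\Bigl(\int|f|^2d\omega_\tau\Bigr)d\tau.$$
Harnack's inequality, applied to the harmonic majorant of $|f|^2$, gives $|f|^2\le C\int|f|^2d\omega_\tau$ on $B(c\sqrt\tau)$. Together with the gradient estimate, this yields (9).

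**Proposition 5.** *Given $K\ge0$ and $0<\eta\le1$, there is $t_0\ge1$ with the following property. Let $f$ be holomorphic near $\{u\le\Lambda T\}$, and suppose*
$$N_f(T)\le K,\qquad\|f\|_{\Lambda T}^2\le\Lambda^K\|f\|_T^2.$$
*Then $N_f\le K+\eta$ on $[t_0,T]$.*

*Proof.* In Steps 1–3, fix $t\ge1$ with
$$\|f\|_{\Lambda t}^2\le\Lambda^{2K+1}\|f\|_t^2.\tag{10}$$
Constants may depend on $K$ but not on $f$ or $t$. By (9), we have $|f|^2+t|\partial f|^2\le Ct^{-n-3}I$ on $\{u\le t\}$. In particular $N=N_f(t)\le C$.

Write $X\simeq Y$ if $|X-Y|\le C\varepsilon I$. By (4), replacing $q$ by $\bar q$ in the integrals below causes an error of this size. When a factor $e$ is present, use $|e||q-\bar q|\le e^2+C|q-\bar q|$.

Define
$$W=\int|Vf-\bar qNf|^2\chi^3,\qquad\Psi=|f|^2u\chi^2,\qquad J=\int e\Psi,\qquad y=\frac{J}{\bar qI}.$$
By Cauchy–Schwarz, $|y|\le C\sqrt\varepsilon$.

*Step 1: the derivative of $N$.* Put $\mathcal E=\frac14\int E_{i\bar j}f_j\bar f_{\bar i}\chi^4$. Integrating by parts and then using (7),
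$$\begin{aligned}\int|Vf|^2\chi^3&=\frac14\int(Vf)_i\,\bar f_{\bar i}\,\chi^4=\frac14\int\bigl(V|\partial f|^2+q|\partial f|^2\bigr)\chi^4+\mathcal E\\&=\int q|\partial f|^2\Bigl(t\chi^3-\frac{n+3}4\chi^4\Bigr)+\mathcal E\\&\simeq\bar q\bigl(tD'-(n+3)D\bigr)+\mathcal E.\end{aligned}$$
Expanding the square gives $W\simeq\int|Vf|^2\chi^3-\bar qND$. By (8), $I\,tN'=tD'-(n+3+N)D$. Therefore
$$W\simeq\bar qI\,tN'+\mathcal E.$$

*Step 2: the term $\mathcal E$.* We have $f_j\bar f_{\bar i}=(|f|^2)_{j\bar i}$. Integrate by parts twice. By (5), the terms in which a derivative falls on $E$ are bounded by
$$C\int|\nabla q|\bigl(|f||\partial f|\chi^4+|f|^2\sqrt t\,\chi^3\bigr)\le C\varepsilon I.$$
Hence
$$\mathcal E\simeq\frac14\int|f|^2E_{i\bar j}(\chi^4)_{j\bar i}=3J-\int|f|^2|E|^2\chi^3\simeq3J.$$
Combining this with Step 1,
$$tN'=\frac{W}{\bar qI}-3y+O(\varepsilon).\tag{11}$$

*Step 3: the derivative of $y$.* Multiply Lemma 4 by $\Psi$ and integrate. The first term on the right gives
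$$\int\Psi\,\bar V(Vq)=-\int(Vq)(\bar V\Psi+nq\Psi)\simeq0.$$
Since $\operatorname{div}Z=2nq$, we obtain
$$\int H|f|^2\chi^2\simeq\int e\bigl(Z\Psi+(2n-1)q\Psi\bigr).$$
From $Zu=2uq$ and $Z|f|^2=2\operatorname{Re}(\bar f\,Vf)$, we compute
$$Z\Psi=(2\bar qN+6q)\Psi-2qt\,\partial_t\Psi+2u\chi^2\operatorname{Re}\bigl(\bar f(Vf-\bar qNf)\bigr).$$
The last term, integrated against $e$, is at most
$$2\sqrt W\Bigl(\int e^2|f|^2u^2\chi\Bigr)^{1/2}\le C\sqrt{W\varepsilon I}$$
in absolute value. Thus
$$\int H|f|^2\chi^2=\bar q\bigl((2N+2n+5)J-2tJ'\bigr)+O\bigl(\varepsilon I+\sqrt{W\varepsilon I}\bigr).$$
By (8) and (4), this becomes
$$2ty'+y=-\frac1{\bar q^2I}\int H|f|^2\chi^2+O\bigl(\varepsilon+\sqrt{\varepsilon W/I}\bigr).\tag{12}$$

*Step 4: integrability of $H$.* Apply (11) and (12) to $f=1$, which satisfies (10) for all $t$. Here $N=W=0$ and $I=ct^{n+3}$, so (11) gives $y=O(\varepsilon)$. Integrating (12) against $dt/t$ then shows that
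$$\int_1^{T}\frac1{\bar q^2t^{n+3}}\Bigl(\int H\chi^2\Bigr)\frac{dt}t$$
is bounded independently of $T$.

By (6), $|H|\le2CuQ-H$. It follows that
$$\varepsilon_1(t):=t^{-n-3}\int|H|\chi^2\qquad\text{satisfies}\qquad\int_1^\infty\varepsilon_1\,\frac{dt}t<\infty.$$

*Step 5: conclusion.* Return to a general $f$. Wherever (10) holds, (11) and (12) give
$$t(N-6y)'\ge\frac W{\bar qI}-C\sqrt{\varepsilon W/I}-C(\varepsilon+\varepsilon_1)\ge-C'(\varepsilon+\varepsilon_1).$$

Let $t_1\in[t_0,T]$ be the smallest number such that $N\le K+\eta$ on $[t_1,T]$. By (8) and the hypothesis at $T$, condition (10) holds throughout $[t_1,T]$. Therefore
$$N(t_1)\le K+C\sup_{t\ge t_0}\sqrt{\varepsilon(t)}+C\int_{t_0}^\infty(\varepsilon+\varepsilon_1)\frac{dt}t.$$
Choose $t_0$ so that the right side is less than $K+\eta$. By continuity, $t_1=t_0$. ∎

**Corollary 6.** *Let $T_i\to\infty$, and let $f_i$ be holomorphic near $\{u\le T_i\}$, with $\|f_i\|_1=1$ and $\|f_i\|_{T_i}^2\le T_i^{\,d}$. Then a subsequence converges locally uniformly to a nonzero element of $\mathcal O_d$.*

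*Proof.* By (8), $d\ge0$. Fix $0<\eta\le1$, and put
$$\phi_i(t)=\log\|f_i\|_t^2-(d+\eta)\log t.$$
Then $\phi_i(1)=0$, $\phi_i(T_i)\le-\eta\log T_i$ and $t\phi_i'\ge-(d+\eta)$.

Let $S_i$ be the last point of $[1,T_i]$ at which $\phi_i=-\frac\eta2\log T_i$. The derivative bound forces $S_i\to\infty$ and $T_i/S_i\to\infty$. Since $\phi_i\le\phi_i(S_i)$ on $[S_i,T_i]$, Proposition 5 applies with $T=S_i$ and $K=d+\eta$. For large $i$ it gives
$$N_{f_i}\le d+2\eta\quad\text{on }[t_0(\eta),S_i].\tag{13}$$

Take $\eta=1$. By (8), (9) and Montel's theorem, the functions $f_i/\|f_i\|_{t_0(1)}$ subconverge to a nonzero holomorphic function on $M$. Its $\|\cdot\|_1$-norm is positive, so the $f_i$ themselves subconverge to some $f\ne0$. Finally, (13) and (9) give $\deg f\le d+2\eta$ for every $\eta$. ∎

## 5. The linear parts

**Proposition 7.** *There are numbers $1\le w_1\le\dots\le w_n$ and a basis of $T_pM$ in which*
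$$d\psi_k(p)=S_kL^k,\qquad L=\operatorname{diag}(\rho^{-w_1},\dots,\rho^{-w_n}),$$
*where both $(S_k)$ and $(S_k^{-1})$ are subexponential.*

*Proof.* The spaces $\mathcal O_d$ are finite dimensional. So we can choose functions $\varphi_1,\varphi_2,\dots$, orthonormal for $\|\cdot\|_1$, with degrees $d_1\le d_2\le\cdots$, such that those with $d_j\le d$ span $\mathcal O_d$. If the list ends, set the next $d_j$ equal to $\infty$.

Let $F_k$ be any component of $\psi_k$, and put
$$F_k^{(j)}=F_k-\sum_{i<j}\langle F_k,\varphi_i\rangle_1\,\varphi_i.$$
We claim that
$$\|F_k^{(j)}\|_1\le\rho^{-d_jk+o(k)},\tag{14}$$
meaning faster than any exponential decay if $d_j=\infty$.

We argue by induction on $j$. By (2), we may choose $T_k=c\rho^{2k}$ with $\{u\le T_k\}\subset U_k$. For $i<j$, the inductive hypothesis gives
$$|\langle F_k,\varphi_i\rangle_1|\le\|F_k^{(i)}\|_1\le\rho^{-d_ik+o(k)}.$$
Since $\|\varphi_i\|_{T_k}\le\rho^{d_ik+o(k)}$ and $|F_k|\le1$, it follows that $\|F_k^{(j)}\|_{T_k}\le e^{o(k)}$.

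If (14) failed, a subsequence of $F_k^{(j)}/\|F_k^{(j)}\|_1$ would satisfy the hypothesis of Corollary 6 for some $d<d_j$. The limit would be a nonzero element of $\mathcal O_d$ orthogonal to $\varphi_1,\dots,\varphi_{j-1}$. This is impossible, so (14) holds.

By (9) and (14), for $v\in T_pM$,
$$d\varphi_i(v)=0\text{ for all }i<j\quad\Longrightarrow\quad|d\psi_k(v)|\le\rho^{-d_jk+o(k)}.\tag{15}$$
Comparison with the lower bound in (3) shows that the covectors $d\varphi_j(p)$ span $T_p^*M$.

Go through these covectors in order, keeping each one that is independent of its predecessors. This gives a basis $\xi_1,\dots,\xi_n$, coming from functions of degrees $w_1\le\dots\le w_n$. Let $v_1,\dots,v_n$ be the dual basis. By (15),
$$|d\psi_k(v_i)|\le\rho^{-w_ik+o(k)}.$$
Cauchy's estimate in the chart $\psi_k$ gives
$$|\xi_i\circ d\psi_k(p)^{-1}|\le\rho^{w_ik+o(k)}.$$
These two bounds say that the columns of $S_k$ and the rows of $S_k^{-1}$ are subexponential. The second bound and the upper bound in (3) give $w_i\ge1$. ∎

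## 6. Proof of Theorem 1

**The formal conjugacy.** We follow the scheme of [AAM, §§1 and 3]. The transition maps $f_k=\psi_{k+1}\circ\psi_k^{-1}$ send $\mathbb B$ into $\mathbb B$ and fix $0$. Hence the germs
$$\tilde f_k=S_{k+1}^{-1}\circ f_k\circ S_k$$
have linear part $L$, and each of their Taylor coefficients is subexponential in $k$.

Fix an integer $m\ge w_n$. We seek polynomial maps $h_k(\zeta)=\zeta+O(|\zeta|^2)$ of degree at most $m$, with subexponential coefficients, such that
$$h_{k+1}\circ\tilde f_k=L\circ h_k\quad\text{modulo terms of degree}>m.\tag{16}$$

Proceed by induction on the degree. Let $c_k$ be the coefficient of $\zeta^\alpha$ in the $i$-th component of $h_k$. Then (16) reads
$$c_{k+1}=\lambda c_k+b_k,\qquad\lambda=\rho^{\,w\cdot\alpha-w_i}.$$
Here $b_k$ is a fixed polynomial in the coefficients of $\tilde f_k$ and the lower-degree coefficients of $h_{k+1}$, so it is subexponential. A subexponential solution is
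$$c_k=-\sum_{l\ge k}\lambda^{k-l-1}b_l\quad\text{if }\lambda>1,\qquad c_k=\sum_{l<k}\lambda^{k-l-1}b_l\quad\text{if }\lambda\le1.$$
In particular, the resonances $\lambda=1$ are no obstruction in this class of sequences.

**Convergence.** Define $\Phi_k=L^{-k}\circ h_k\circ S_k^{-1}\circ\psi_k$ on $U_k$. In the basis of Proposition 7, $d\Phi_k(p)$ is the identity.

The map $h_{k+1}\circ S_{k+1}^{-1}\circ f_k-L\circ h_k\circ S_k^{-1}$ is bounded by $e^{o(k)}$ on $\mathbb B$. By (16), it vanishes to order $m+1$ at $0$. The Schwarz lemma and (2) therefore give, on $U_l$ and for $k\ge l$,
$$|L^l(\Phi_{k+1}-\Phi_k)|\le\rho^{w_n(k+1-l)}e^{o(k)}|\psi_k|^{m+1}\le e^{o(k)}\rho^{-(k-l)}.$$
So $\Phi_k$ converges locally uniformly to a holomorphic map $z:M\to\mathbb C^n$.

Summing over $k\ge l$, we see that $\Theta_l=L^l\circ z\circ\psi_l^{-1}$ satisfies
$$\sup_{\mathbb B}|\Theta_l|\le e^{o(l)},\qquad\Theta_l(0)=0,\qquad D\Theta_l(0)=S_l^{-1}.$$
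By Cauchy's estimates and the quantitative inverse function theorem, $\Theta_l$ is injective on a ball about $0$ of radius $e^{-o(l)}$. Its image also contains a ball about $0$ of radius $e^{-o(l)}$.

By (2), any two points of $M$ are mapped by $\psi_l$ into the first ball when $l$ is large. Hence $z$ is injective. Moreover,
$$\{\zeta:|\zeta_i|<\rho^{w_il-o(l)}\ \forall i\}\ \subset\ z(U_l)\ \subset\ \{\zeta:|\zeta_i|<\rho^{w_il+o(l)}\ \forall i\}.\tag{17}$$
Thus $z$ is surjective, and (2) gives $\max_i|z_i|^{1/w_i}=r^{1+o(1)}$.

**Part (a).** By (17), $\deg z^\alpha\le w\cdot\alpha$. Conversely, let $f\in\mathcal O_d$. Cauchy's estimate on the inner polydisc of (17) bounds the coefficient of $\zeta^\alpha$ in $f\circ z^{-1}$ by $\rho^{(d-w\cdot\alpha)l+o(l)}$. This coefficient therefore vanishes when $w\cdot\alpha>d$.

**Part (b).** The inequality follows from (a) and $w_i\ge1$. Equality requires $z_i^d\in\mathcal O_d$ for each $i$, so all $w_i=1$. The gradient estimate then gives $|dz_i|\le r^{o(1)}$.

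The function $\log|dz_1\wedge\dots\wedge dz_n|_g^2$ is a potential for the Ricci form. It is thus plurisubharmonic on $\mathbb C^n$ and bounded above by $o(\log|z|)$, hence constant. So $\mathrm{Ric}=0$.

Now $\mathrm{OB}\ge0$ makes the holomorphic sectional curvature nonpositive. Its average at each point is a multiple of the scalar curvature, which is zero. Hence $g$ is flat. ∎

## 7. Proof of Theorem 2

Let $g(s)$ be Shi's maximal Kähler–Ricci flow of bounded curvature. It preserves $\mathrm{OB}\ge0$ (Cao–Hamilton; see [LN]). By averaging, $\mathrm{OB}\ge0$ implies that the scalar curvature $\mathrm{Sc}$ is nonnegative.

Together with the Sobolev inequality, this bounds Perelman's entropy $\mu(g,\tau)$ below uniformly in $\tau$. By entropy monotonicity [P, CTY], the flow is $\kappa$-noncollapsed at all scales and times, for a single $\kappa>0$.

**The flow is immortal and satisfies (1).** Suppose $s|\mathrm{Rm}|$ is unbounded, as it would be at a finite-time singularity. Rescale at points $(x_i,s_i)$ where $s|\mathrm{Rm}|$ tends to infinity and is at least half its supremum over $M\times[0,s_i]$. The limit is a complete, nonflat, $\kappa$-noncollapsed ancient flow with bounded curvature and $\mathrm{OB}\ge0$.

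Such a flow has $\mathrm{BK}\ge0$ by Li–Ni [LN]. By Y. Li [Li, Theorem 1.1], it is a product $Y\times\mathbb C^j$ with $Y$ compact Hermitian symmetric. Here $1\le\dim Y\le n-1$, since the limit is nonflat and noncompact.

A line in an irreducible factor of $Y$ is a smooth rational curve of anticanonical degree at most $\dim Y+1\le n$. The tangent bundle is globally generated along it, so the curve is unobstructed and persists under small changes of the complex structure. Hence $M$ contains a smooth rational curve whose normal bundle has degree at most $n-2$.

On the other hand, $\mathrm{OB}(g)>0$ makes this normal bundle positive, since curvature increases in quotients. Its degree is then at least $n-1$, a contradiction. So $s|\mathrm{Rm}|$ is bounded and the flow is immortal. Noncollapsing gives the injectivity radius bound in (1).

**A strict Ricci bound.** Let $\lambda_1\le\dots\le\lambda_n$ be the Ricci eigenvalues. In the barrier sense,
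$$(\partial_s-\Delta)\lambda_1\ge2\sum_kR_{1\bar1k\bar k}\lambda_k=2\lambda_1^2+2\sum_{k>1}R_{1\bar1k\bar k}(\lambda_k-\lambda_1)\ge2\lambda_1^2.$$

Consider all complete $n$-dimensional Kähler–Ricci flows on $(0,\infty)$ with $\mathrm{OB}\ge0$ that satisfy (1) with the given $a$. This class is scale invariant and compact under pointed convergence. So the supremum $\theta$ of $-2s\lambda_1$ over the class is attained by some flow at $s=1$.

Suppose $\theta\ge1$. On that flow, $v=\lambda_1+\theta/(2s)$ is nonnegative and satisfies $(\partial_s-\Delta)v\ge-2\theta v/s$. The strong maximum principle gives $v\equiv0$ for $s\le1$. Consequently,
$$(\partial_s-\Delta)\mathrm{Sc}=2|\mathrm{Ric}|^2\ge s^{-2}\qquad(s\le1).$$
Since $\mathrm{Sc}\ge0$, the maximum principle on $[\delta,1]$ gives $\mathrm{Sc}(\cdot,1)\ge\delta^{-1}-1$ for every $\delta>0$. This is absurd, so $\theta<1$.

**The basin.** The metrics $\hat g=g(s)/s$ have uniformly bounded geometry and satisfy
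$$-C\hat g\le s\,\partial_s\hat g\le-(1-\theta)\hat g.$$
For $\rho$ large, the charts constructed as in Section 2 are therefore nested and exhaust $M$. On a fixed ball, their transition maps satisfy $\nu|\zeta|\le|f_k(\zeta)|\le\frac12|\zeta|$ for some $\nu>0$.

Thus $M$ is the abstract basin of a uniformly attracting sequence, in the sense of [AAM, §5]. By Fornæss–Stensønes (see the appendix of [AAM]), it is the basin of a uniformly attracting sequence of automorphisms of $\mathbb C^n$. Every such basin is biholomorphic to $\mathbb C^n$ by [BV]. ∎
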